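\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\KK}{\mathscr{K}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

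\title{On round parts of the nef cone of a Calabi--Yau manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a simply connected projective manifold of any dimension, with trivial canonical bundle and Picard number at least three. We prove that either the extremal rays of the nef cone of $X$ have measure zero in its boundary, or the nef cone is a quadric cone on which $\Aut(X)$ acts as an arithmetic group. Thus a nef cone with a round part is entirely round and satisfies Morrison's cone conjecture. This extends theorems of Kov\'acs and Matsushita to manifolds for which no Torelli theorem is available. The main step is a two-sided estimate for the second Chern class.
\end{abstract}

\maketitle

\section{Introduction}

We first fix the manifolds and the cones which we study. The ground field is $\CC$.

\begin{definition}
A Calabi--Yau manifold is a simply connected projective manifold with trivial canonical bundle. It is strict if its dimension $n$ is at least three and its Ricci-flat K\"ahler metrics have holonomy $\mathrm{SU}(n)$.
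\end{definition}

By \cite{Be}, a Calabi--Yau manifold is a product of strict Calabi--Yau manifolds and irreducible symplectic manifolds.

\begin{definition}
Let $X$ be a projective manifold of dimension $n$ and Picard number $\rho$. The nef cone $\Nef(X)$ is the closure of the ample cone in $\NS(X)\otimes\RR$, and the intersection form is the polynomial $P(x)=x^n$ on this space. We give $\partial\Nef(X)$ the $(\rho-1)$-dimensional Hausdorff measure. A round part of $\Nef(X)$ is a nonempty open subset of $\partial\Nef(X)$ all of whose points lie on extremal rays.
\end{definition}

Kov\'acs \cite{Ko} found that the nef cone of a $K3$ surface with $\rho\ge3$ is either entirely round or has no round part. Matsushita extended this to irreducible symplectic manifolds.

\begin{theorem}[\cite{Ko}, \cite{Ma}]\label{KM}
Let $X$ be a projective irreducible symplectic manifold with $\rho\ge3$. Then $\Nef(X)$ is either the closed positive cone of the Beauville--Bogomolov form, or an intersection of half spaces defined by MBM classes.
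\end{theorem}

Matsushita constructs isometries of $H^2(X,\ZZ)$ and turns them into automorphisms by the global Torelli theorem. For an arbitrary Calabi--Yau manifold, Morrison's cone conjecture \cite{Mo} predicts that the non-polyhedral part of the nef cone is always accounted for by automorphisms. It asks for a rational polyhedral fundamental domain for the action of $\Aut(X)$ on the convex hull of the rational points of $\Nef(X)$. See \cite{AV} for the irreducible symplectic case, and \cite{Wi}, \cite{LOP} for the strict case, in which the conjecture is open.

For a strict Calabi--Yau manifold, $P$ need not be a power of a quadratic form, and there is no arithmetic group with which to begin. The recent semiampleness theorems \cite{EM}, \cite{OA} concern rational nef classes, whereas a hypersurface of large degree may have no rational point. Our first result is that the alternative of Kov\'acs holds nevertheless, in a form which is stronger than the absence of round parts.

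\begin{theorem}\label{main_1}
Let $X$ be a Calabi--Yau manifold of dimension $n$ with $\rho\ge3$. Then exactly one of the following holds.
\begin{itemize}
\item[(1)] The union of the extremal rays of $\Nef(X)$ has measure zero in $\partial\Nef(X)$.
\item[(2)] The dimension $n$ is even, and $P$ is proportional to $q^{n/2}$ for a rational quadratic form $q$ of signature $(1,\rho-1)$. The cone $\Nef(X)$ is the closure of a component of $\{q>0\}$, and the image of $\Aut(X)$ in $O(\NS(X),q)$ has finite index.
\end{itemize}
In case {\rm (2)}, Morrison's cone conjecture holds for $X$.
\end{theorem}

\begin{remark}
In particular, $\Nef(X)$ has no round part if $n$ is odd, if $\Aut(X)$ is finite, or if $X$ has a nontrivial birational contraction to a projective variety.
\end{remark}

The second result has the form of Theorem \ref{KM}. We call an irreducible form nondegenerate if its projective hypersurface has generically finite Gauss map. This holds for every smooth hypersurface of degree at least two.

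\begin{theorem}\label{main_2}
Let $X$ be a Calabi--Yau manifold with $\rho\ge3$, and assume that every irreducible factor of $P$ over $\CC$ is nondegenerate. Let $\NN(X)$ be the set of rational curves which span extremal rays of $\overline{\mathrm{NE}}(X)$. If $X$ is not as in Theorem \ref{main_1} {\rm (2)}, then almost every point of $\partial\Nef(X)$ is big, and
\[
 \Nef(X)=\{x\mid x\cdot C\ge0 \text{ for all } C\in\NN(X)\},\qquad
 \overline{\mathrm{NE}}(X)=\overline{\sum_{C\in\NN(X)}\RR_{\ge0}[C]}.
\]
\end{theorem}

We do not prove the cone conjecture in case (1) of Theorem \ref{main_1}. Our method also leaves the following question open.

\begin{problem}
Is the assumption on $P$ in Theorem \ref{main_2} superfluous when $X$ is strict?
\end{problem}

The third result is the estimate which produces the quadratic form. Its constants do not depend on the manifold.

\begin{theorem}\label{main_3}
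For every $n\ge3$ there are positive constants $m$ and $C$ with the following property. Let $X$ be a strict Calabi--Yau manifold of dimension $n$ and $\omega$ an ample real class. Assume that
\[
 E\cdot\omega^{n-1}\ge m\,(\omega^n)^{(n-1)/n}
\]
for every nonzero pseudoeffective class $E\in\NS(X)$. Then
\[
 C^{-1}(\omega^n)^{(n-2)/n}\le c_2(X)\cdot\omega^{n-2}\le C\,(\omega^n)^{(n-2)/n}.
\]
\end{theorem}

Here is how it is used. Suppose that $P$ vanishes to order $e<n/2$ along a curved part of $\partial\Nef(X)$. A count of rational points near a hypersurface shows that the assumption of Theorem \ref{main_3} holds for classes arbitrarily close to almost every point of this part. Then $c_2(X)\cdot x^{n-2}$ vanishes there to order $e-2e/n$, which is not an integer.

\begin{remark}
Section 2 builds on the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL}, the foliations of Hwang and Keum \cite{HK}, and the successive minima of Ambro and Ito \cite{AI} and of Fulger and Lozovanu \cite{FL}. For the lower bound in Theorem \ref{main_3} we take two copies of a variety, fix the total weight of the sections, and compare a general point with the diagonal. As far as we recall, such a comparison, made by means of the Frobenius morphism, occurs in the recent work on nonvanishing (compare \cite{OA}), and we do not claim this idea. Here it is applied to the tangent bundle and carried out with a Wronskian. No result of \cite{EM} or \cite{OA} is used.
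\end{remark}

Section 2 constructs the subsheaves on which the argument rests. Theorem \ref{main_3} is proved in Section 3, and Theorems \ref{main_1} and \ref{main_2} are deduced in Sections 4 and 5.

\section{Construction of subsheaves of the tangent sheaf}

In this section $Z$ is a projective manifold of dimension $N$ and $L$ is a big $\QQ$-divisor. The letter $k$ denotes a positive integer such that $kL$ is integral. We fix a countable algebraically closed field $\Bbbk$ over which all data are defined. A point of $Z$ is \emph{generic} if it lies on no proper closed subset defined over $\Bbbk$. The group $\Aut(\CC/\Bbbk)$ acts transitively on generic points.

Let $z$ be generic and $\tau\ge0$. Let $V_\tau(k)$ be the space of sections of $kL$ with multiplicity greater than $\tau k$ at $z$, and let $B_\tau(z)$ be the common zero locus of all $V_\tau(k)$. It is the zero locus of $V_\tau(k)$ for each sufficiently divisible $k$. We put
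\[
 \lambda_i=\lambda_i(L):=\inf\{\tau\mid\dim_zB_\tau(z)\ge i\}.
\]
Then $0<\lambda_1\le\dots\le\lambda_N$, and $\lambda_N$ is the supremum of $\mult_z(\sigma)/k$ over all $k$ and all nonzero sections $\sigma$ of $kL$.

Let $G(k,j)\subset\Sym^j\Omega_{Z,z}$ be the space of terms of degree $j$ of the sections of $kL$ with multiplicity at least $j$ at $z$. We regard its elements as polynomials on $T_zZ$. These spaces are multiplicative. Since $z$ is generic, such a section extends to a family of sections $\sigma(z',\cdot)$ with multiplicity at least $j$ at the moving point $z'$. Differentiation in $z'$ gives $\partial_vG(k,j)\subset G(k,j-1)$ for $v\in T_zZ$. Define
\[
 \theta(v):=\sup\{j/k\mid \varphi(v)\ne0\text{ for some }\varphi\in G(k,j)\}.
\]
If $\varphi\in G(k,j)$ and $\partial_v^i\varphi\neq0$, then some derivative of $\varphi$ of order $j-i$ does not vanish at $v$. Hence
\begin{equation}\label{width}
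 \partial_v^i\varphi=0\quad\text{for }\varphi\in G(k,j)\text{ and }i>k\theta(v).
\end{equation}
It is also clear from the definitions that
\begin{equation}\label{cone}
 \theta\le\tau\quad\text{on the tangent cone of }B_\tau(z)\text{ at }z.
\end{equation}

We use B\'ezout's theorem in the following form. The isolated common zeros of $N$ sections of $kL$ outside the base locus of $|kL|$ have total multiplicity at most $k^N\vol(L)$. This is seen by resolving the base locus.

The second part of the next lemma is due to \cite{AI}. We include the proof because we need the first part as well.

\begin{lemma}\label{minima}
{\rm (1)} For every basis $v_1,\dots,v_N$ of $T_zZ$ we have $\vol(L)\le N!\prod\theta(v_i)$.

{\rm (2)} We have $\prod\lambda_i\le\vol(L)\le N!\prod\lambda_i$.
\end{lemma}

\begin{proof}
We have $h^0(kL)=\sum_j\dim G(k,j)\le\prod(k\theta(v_i)+1)$ by (\ref{width}). This gives (1). By (\ref{cone}), for any $\eta>0$ we can choose a basis successively with $\theta(v_i)\le\lambda_i+\eta$. This gives the upper bound in (2).

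Take $0<\tau_i<\lambda_i$. Since $\dim_zB_{\tau_i}(z)<i$, general sections $\sigma_i\in V_{\tau_i}(k)$, chosen in the order $i=N,\dots,1$, have $z$ as an isolated common zero. Its multiplicity is at least $k^N\prod\tau_i$, and the lower bound follows.
\end{proof}

A class $\gamma\in N_1(Z)_\RR$ is movable if it is nonnegative on all effective divisors. We write $\deg\FF=c_1(\FF)\cdot\gamma$. Harder--Narasimhan filtrations exist for every movable class, and $\mu_{\max}$ is additive on tensor products modulo torsion \cite{GKP}.

\begin{prop}\label{foliation}
Put $\Lambda=2^{N+4}N\cdot N!$, and assume that $\lambda_{d+1}\ge\Lambda\lambda_d$ for some $1\le d<N$. Then there is a saturated subsheaf $\FF\subset T_Z$ of rank $d$ with the following properties.
\begin{itemize}
\item[(1)] Through a generic point $z$ there passes a subvariety $F_z$ of dimension $d$ whose tangent space at a general point is given by $\FF$. It coincides near $z$ with $B_\tau(z)$ for $\lambda_d<\tau<\lambda_{d+1}/2$. A section of $kL$ with multiplicity $j$ at $z$ has multiplicity at least $j-k\lambda_d$ along $F_z$.
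\item[(2)] If $\gamma$ is a movable class for which $\Omega_Z$ is semistable of degree zero, then
\[
 0\le-\deg\FF\le\Lambda\,(L\cdot\gamma)/\lambda_{d+1}.
\]
\end{itemize}
\end{prop}

\begin{proof}
(1) Let $y\in B_\tau(z)$ be a generic point of $Z$. We first show that every section $\sigma$ of $kL$ satisfies
\begin{equation}\label{diff}
 \mult_y\sigma\ge\mult_z\sigma-\tau k.
\end{equation}
Put $j=\mult_z\sigma$. By linearity it suffices to treat the value at $z'=z$ of a family $\sigma(z',\cdot)$, defined over $\Bbbk$, which vanishes to order at least $j$ along the diagonal. Let $Y\subset Z\times Z$ be the $\Bbbk$-closure of $(z,y)$, and let $u$ be the multiplicity of the family along $Y$. As $Y$ dominates the second factor, it is transverse to $Z\times\{y\}$ at $(z,y)$. So some derivative of order $u$ in $z'$ does not vanish at $(z,y)$. At $z'=z$ this derivative is a section of $kL$ with multiplicity at least $j-u$ at $z$. Hence $j-u\le\tau k$, which proves (\ref{diff}). In particular $B_\tau(y)\subset B_{2\tau}(z)$.

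Now let $\lambda_d<\tau<\lambda_{d+1}/2$. Both $B_\tau(z)$ and $B_{2\tau}(z)$ have dimension $d$ at $z$, so they have a common component $F$ of dimension $d$ through $z$. A very general point $y$ of $F$ is generic in $Z$, is smooth on $F$, and lies on no other component of $B_{2\tau}(z)$. Near $y$ the set $B_\tau(y)$ is contained in $F$ and has dimension $d$, so it equals $F$.

All generic points are conjugate. Hence $B_\tau(z)$ is smooth at $z$, and $F_z:=F$ is its only component through $z$. It does not depend on $\tau$, and $F_y=F_z$ for very general $y\in F_z$. The space $T_zF_z$ is defined over $\Bbbk(z)$ and determines $\FF$. The last assertion of (1) is (\ref{diff}) with $\tau\to\lambda_d$.

(2) By (\ref{cone}) we have $\theta\le\lambda_d$ on $\FF_z$. Let $v\notin\FF_z$. In the proof of Lemma \ref{minima} the vectors $v_1,\dots,v_d$ lie in $\FF_z$, so we may take $v_{d+1}=v$ and continue as before. Comparing (1) of that lemma with the lower bound in (2), we obtain
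\begin{equation}\label{transverse}
 \theta(v)\ge\lambda_{d+1}/N!\qquad(v\notin\FF_z).
\end{equation}

Put $\delta=-\deg\FF\ge0$. The annihilator $\NN\subset\Omega_Z$ of $\FF$ has degree $-\delta$. Let $\NN/\NN'$ be the last quotient of its Harder--Narasimhan filtration. Semistability of $\Omega_Z$ gives
\[
 \mu_{\max}(\NN')\le0,\qquad\mu_{\max}(\NN/\NN')\le-\delta/N,\qquad\mu_{\max}(\Omega_Z/\NN)\le\delta.
\]
Outside a subset of codimension two, $\Sym^j\Omega_Z$ has a decreasing filtration, lexicographic in $(a,b)$, with quotients
\[
 \Sym^a\NN'\otimes\Sym^b(\NN/\NN')\otimes\Sym^c(\Omega_Z/\NN),\qquad a+b+c=j.
\]
Such a quotient has $\mu_{\max}\le(c-b/N)\delta$. A nonzero form at $z$ has a leading index $(a,b,c)$, and this index is additive under multiplication. By (\ref{width}), $c\le k\lambda_d$ for the forms in $G(k,j)$.

Choose $v$ which is annihilated by $\NN'_z$ but not by $\NN_z$. By (\ref{transverse}) there is $\varphi\in G(k_1,j_1)$ with $\varphi(v)\neq0$ and $j_1\ge k_1\lambda_{d+1}/(2N!)$. Its leading index has $a=0$. Therefore it has $b\ge k_1\tau_0$, where $\tau_0=\lambda_{d+1}/(4N!)$.

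Let $k$ be a multiple of $k_1$. Filter the trivial bundle $H^0(2kL)\otimes\OO_Z$ by the order of vanishing at the moving point. The $j$-th quotient is a subsheaf of $\Sym^j\Omega_Z\otimes\OO(2kL)$ with fibre $G(2k,j)$ at $z$. Refine by the filtration above. Multiplication by $\varphi^{k/k_1}$ shows that the pieces with $b\ge k\tau_0$ have total rank at least $h^0(kL)$. Adding the degrees of all pieces, we get
\[
 0\le h^0(2kL)\,(2k\,L\cdot\gamma+2k\lambda_d\delta)-h^0(kL)\,k\tau_0\delta/N.
\]
As $k\to\infty$ this becomes $\tau_0\delta/N\le2^{N+1}(L\cdot\gamma+\lambda_d\delta)$, that is,
$2\lambda_{d+1}\delta\le\Lambda\,L\cdot\gamma+\Lambda\lambda_d\delta$.
Since $\Lambda\lambda_d\le\lambda_{d+1}$, assertion (2) follows.
\end{proof}

\section{Proof of Theorem \ref{main_3}}

After scaling and perturbing $\omega$, and changing $m$ by a bounded factor, we may assume that $\omega$ is rational, that $1\le\omega^n\le2$, and that
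\begin{equation}\label{gap}
 E\cdot\omega^{n-1}\ge m\quad\text{for all nonzero pseudoeffective }E\in\NS(X).
\end{equation}
We impose finitely many lower bounds on $m$, each depending only on $n$. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$, which may change from line to line. We identify $\mathrm{Pic}(X)$ with $\NS(X)$.

Let $B$ be $X$ or $X\times X$. A \emph{tensor bundle} on $B$ is a direct summand of a direct sum of tensor powers of $\Omega_B$. Since $K_B$ is trivial, $T_B$ is a tensor bundle. We use two facts.
\begin{itemize}
\item If $\GG$ is a subsheaf of a tensor bundle, then $-c_1(\GG)$ is pseudoeffective. This follows from \cite{CP}: when $K_B$ is pseudoeffective, so is the determinant of every torsion free quotient of $\Omega_B^{\otimes p}$.
\item Sections of tensor bundles are parallel, by the Bochner principle \cite{Be}. So they are invariant under $\mathrm{SL}_n$ or $\mathrm{SL}_n\times\mathrm{SL}_n$, respectively. In particular $H^0(\Sym^j\Omega_B)=0$ for $j>0$. Moreover $\Sym^j\Omega_X$ is stable, being an irreducible Hermitian--Einstein bundle, and $c_2(X)\cdot\omega^{n-2}>0$.
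\end{itemize}

Let $Z$ and $W$ be the bundles of lines in $T_X$ and $T_{X\times X}$. Their dimensions are $2n-1$ and $4n-1$. On either of them $\pi$ is the projection, and $\xi$ is the tautological class with $\pi_*\OO(j\xi)=\Sym^j\Omega_B$. We omit $\pi^*$ for divisors. For rational $s>0$ we put
\[
 L_s:=\omega+s\xi\ \text{ on }Z,\qquad M_s:=\omega_1+\omega_2+s\xi\ \text{ on }W,
\]
where $\omega_i$ is the pull back of $\omega$ from the $i$-th factor. We write $r_j=\rank\Sym^j\Omega_X$.

We prepare three lemmas. Fix $a$ such that $a\omega$ is very ample, and take a general flag $X=X_n\supset\dots\supset X_1$ cut out by members of $|a\omega|$. We take $a$ so large that $\Omega_X|_{X_1}$ is semistable, by the Mehta--Ramanathan theorem.

\begin{lemma}\label{count}
There is a constant $b_0=b_0(n,a)$ with the following property. Let $\GG$ be a subsheaf of rank $r$ of a tensor bundle $\EE$ on $X$, let $k\in a\ZZ$, and let the flag be general with respect to $\GG$. Consider the space of sections of $\EE(k\omega)|_{X_p}$ which lie generically in $\GG(k\omega)$. It is zero for $k<0$, and for $k\ge0$ its dimension is at most
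\[
 r\,a^{n-p}\,\omega^n\,(k+b_0)^p/p!.
\]
Consequently, if $F$ is the fibre of $Z\to X$ over a generic point, then
\begin{equation}\label{volumes}
 \vol(L_s)\le C\vol_{Z|F}(L_s)\le Cs^{n-1},\qquad\vol(M_s)\le Cs^{2n-1}.
\end{equation}
\end{lemma}

\begin{proof}
For $p=1$ we count sections of a bundle of rank $r$ with $\mu_{\max}\le ka^{n-1}\omega^n$. There are none if $k<0$, and the dimension is at most $r(ka^{n-1}\omega^n+1)$ otherwise. For $p>1$, filter by the order of vanishing along $X_{p-1}$ and sum the bounds for $k,k-a,k-2a,\dots$. For the first inequality in (\ref{volumes}), take for $\GG(k\omega)$ the subsheaf generated by $H^0(\Sym^{sk}\Omega_X(k\omega))$. For the last, use
\begin{equation}\label{kunneth}
 H^0(W,kM_s)=\bigoplus_{j+j'=sk}H^0(Z,k\omega+j\xi)\otimes H^0(Z,k\omega+j'\xi).\qedhere
\end{equation}
\end{proof}

\begin{lemma}\label{round}
If $m$ is large, then the following hold for all $s\ge1$.
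\begin{itemize}
\item[(1)] $\lambda_n(\omega)\le C$.
\item[(2)] A nonzero section of $k\omega+j\xi$ on $Z$ with $k>0$ and $j\le sk$ has multiplicity at most $Cks^{(n-1)/(2n-1)}$ at a generic point.
\item[(3)] If $M_s$ is big, then $\lambda_{4n-1}(M_s)\le Cs^{(2n-1)/(4n-1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(Y,L)$ be one of $(X,\omega)$, $(Z,L_t)$ with $0<t\le s$, and $(W,M_s)$. Assume that $L$ is big, and put $N=\dim Y$. We bound $\lambda_N(L)$ in these three cases, in this order. The second case gives (2). Indeed, if $j>0$, then $L_{j/2k}$ is big and $2kL_{j/2k}=(k\omega+j\xi)+k\omega$. If $j=0$, we use (1).

We define a class $\gamma$ on $Y$ by the conditions $\xi\cdot\gamma=0$ and $x\cdot\gamma=x\cdot\omega^{n-1}$ for classes $x$ coming from a factor $X$. If $j\xi+x$ is effective, then $\OO(-x)\subset\Sym^j\Omega_B$, so $x$ is pseudoeffective. Hence $\gamma$ is movable. Moreover every nonzero effective divisor has positive degree, because $H^0(\Sym^j\Omega_B)=0$ for $j>0$.

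For $Y=Z$ or $W$, the bundle $\Omega_Y$ is an extension of $\Omega_{Y/B}\subset\pi^*\Omega_B(-\xi)$ by $\pi^*\Omega_B$. Suppose that a subsheaf of $\Omega_Y$ or of $\pi^*T_B$ has determinant $-j\xi-x$. Taking a leading term in an exterior power and pushing forward, we embed $\OO(-x)$ in a tensor bundle. So by (\ref{gap}), either $x=0$ or the degree of the subsheaf is at most $-m$. The same holds for $Y=X$. In particular $\Omega_Y$, $T_Y$ and $\pi^*T_B$ are semistable of degree zero.

By (\ref{volumes}) there is nothing to prove unless $\lambda_N\ge\max\{1,\Lambda^N\vol(L)^{1/N}\}$. Assume this. Since $\lambda_1\le\vol(L)^{1/N}$, there is a largest $d$ with $\lambda_{d+1}\ge\Lambda\lambda_d$, and for it $\lambda_{d+1}\ge\Lambda^{-N}\lambda_N$. The sheaf $\FF$ of Proposition \ref{foliation} satisfies $-\deg\FF\le4\Lambda^{N+1}$. Its annihilator has the same degree. Taking $m>4\Lambda^{N+1}$, we get $\deg\FF=0$. For $Y=X$ this contradicts the stability of $T_X$, and (1) is proved.

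\begin{claim}\label{vertical}
If $Y=Z$, then $\FF=T_{Z/X}$. If $Y=W$, then $\FF$ contains the generator of the action of $\CC^*$ given by $[v_1:v_2]\mapsto[\zeta v_1:v_2]$.
\end{claim}

\begin{proof}
Let $\HH\subset\pi^*T_B$ be a nonzero subsheaf of degree zero. Its determinant gives a section of $\bigwedge^pT_B\otimes\Sym^j\Omega_B$, which is parallel. Therefore the subspace $\HH_v$ depends equivariantly on the general tangent vector $v$, and is invariant under the stabilizer of $v$.

For $Y=Z$ it follows that $\HH_v$ is $\CC v$ or the whole space. Let $Y=W$ and $v=v_1+v_2$. If $\HH_v$ contains $w_1+w_2$ with $w_i\notin\CC v_i$, a transvection fixing $v_i$ shows that $v_i\in\HH_v$. Hence $\HH_v$ always contains a nonzero vector $a_1v_1+a_2v_2$, where $a_1,a_2$ can be taken constant by equivariance. If $\HH_v\supsetneq\CC v$, it contains both $v_1$ and $v_2$.

The sheaf $\FF_0=\FF\cap T_{Y/B}$ and the image $\FF_1$ of $\FF$ in $\pi^*T_B$ have nonpositive degrees with sum zero. So both degrees vanish.

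Suppose that $\FF_0=0$. Then $\FF\cong\FF_1$, and $\FF_1$ agrees with its saturation outside codimension two, since nonzero effective divisors have positive degree. Hence the section $v$, respectively $a_1v_1+a_2v_2$, of $\pi^*T_B(\xi)$ lifts to a section of $T_Y(\xi)$. In the second case we may assume $a_1\ne0$. We restrict to the copy of $Z$ on which the second point is fixed and $v_2=0$, and apply the differential of the first projection $W\dashrightarrow Z$. In either case we obtain a section of $T_Z(\xi)$ which lifts $v$.

Locally on $X$, this section has the form
\[
 \sum v^i\partial_{x^i}-\sum\Gamma^i_{jl}v^jv^l\partial_{v^i}.
\]
Here $\Gamma$ is a torsion free holomorphic connection, determined up to projective equivalence. Exactly one representative makes the holomorphic volume form parallel. These representatives glue to a holomorphic connection on $T_X$. This forces $c_2(X)=0$ in real cohomology, a contradiction.

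Thus $\FF_0\neq0$. We apply the description of $\HH$ to the preimage of $\FF_0(-\xi)$ under $\pi^*T_B\to T_{Y/B}(-\xi)$. This proves the claim for $W$, and gives $\FF\supset T_{Z/X}$ for $Z$. In the latter case $F_z$ is a union of fibres. So $\FF_1$ is constant along a general fibre and is $\mathrm{SL}_n$-invariant. As $d<N$, it is zero.
\end{proof}

Let $Y=Z$. Then $F_z$ is a fibre $F$. For $\tau=\lambda_{d+1}/3$, the intersection of $n$ general members of $V_\tau(k)$ has $F$ as a component, and each of them has multiplicity at least $k\lambda_{d+1}/4$ along $F$. Cut this intersection by $n-1$ general members of $|kL|$. The restricted volume is the asymptotic moving intersection number \cite[Theorem 2.13]{ELMNP}. So B\'ezout's theorem gives
\[
 \vol(L)\ge(\lambda_{d+1}/4)^n\vol_{Z|F}(L).
\]
By (\ref{volumes}) we have $\lambda_{d+1}\le C$, and hence $\lambda_N\le C$. This proves (2).

Let $Y=W$. Then $F_z$ is $\CC^*$-invariant. Some nonzero section of some $kM_s$ has multiplicity at least $k\lambda_N/2$ along $F_z$, and the same is true of its components in (\ref{kunneth}). Each component is a section on $Z\times Z$. By (2), applied to bases adapted to the orders of vanishing on the two factors, a nonzero component has multiplicity at most $2Cks^{(n-1)/(2n-1)}$ at a generic point. Since $\frac{n-1}{2n-1}<\frac{2n-1}{4n-1}$, this proves (3).
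\end{proof}

Let $\GG$ be a torsion free sheaf on $X$ and $A$ a rational class. The twist $\GG\langle A\rangle$ is \emph{weakly positive} if, for every ample rational class $A'$, the sheaf $(\Sym^k\GG)^{**}(kA+kA')$ is generically generated for sufficiently divisible $k$. Then $c_1(\GG)+\rank(\GG)A$ is pseudoeffective. Weak positivity passes to quotients and tensor products.

We use the following form of the weak positivity theorem \cite[Theorem 4.13]{Ca}, \cite{Fu}. Let $f\colon Y\to X$ be a surjective morphism of projective manifolds, $(Y,\Delta)$ a klt pair with simple normal crossings, and $D$ a divisor with $D+f^*A\sim_\QQ K_{Y/X}+\Delta$. Then $(f_*\OO(D))\langle A\rangle$ is weakly positive. The case of rational $A$ reduces to that of integral $A$ by a general Bloch--Gieseker cover \cite[Theorem 4.1.10]{La}.

\begin{lemma}\label{positive}
Let $\eta>0$. Assume that $\eta\le s\le\eta^{-1}$, that $\vol(L_s)\ge\eta$, and that $m$ is large in terms of $n$ and $\eta$. Then $\Omega_X\langle2\omega/s\rangle$ is weakly positive. Moreover it is nef on every curve which is not contained in a certain closed subset of codimension at least two.
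\end{lemma}

\begin{proof}
Put $N=2n-1$ and $L=L_s$. Lemmas \ref{minima} and \ref{round} give $\lambda_1(L)>\lambda$ for some $\lambda=\lambda(n,\eta)>0$. Fix an integer $b=b(n,\eta)\ge2nN$ with $b\lambda/s>n$. For sufficiently divisible $k$, take a log resolution $\nu\colon Z'\to Z$ with $\nu^*|kL|=|M|+E$ and $|M|$ free. Put $t=b/(sk)$ and
\[
 D:=K_{Z'}+b\nu^*\xi-\lfloor tE\rfloor,\qquad\text{so that}\qquad D+(b/s)\omega\sim_\QQ K_{Z'}+tM+\{tE\}.
\]
Since $K_Z=-n\xi$, we have
\[
 \GG:=(\pi\nu)_*\OO(D)=\pi_*\bigl(\mathscr J\otimes\OO((b-n)\xi)\bigr)\subset\Sym^{b-n}\Omega_X,
\]
where $\mathscr J$ is the multiplier ideal of $t\cdot|kL|$.

A generic point $z$ is isolated in $B_\lambda(z)$. So the Seshadri constant of $tM$ at $z$ is at least $b\lambda/s>n$. Kawamata--Viehweg vanishing on the blow up at $z$ of the fibre of $\pi\nu$ gives a section of $D$ on this fibre which does not vanish at $z$. Hence $\GG\neq0$.

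The sheaf $\GG\langle b\omega/s\rangle$ is weakly positive, so $-c_1(\GG)\cdot\omega^{n-1}\le2r_{b-n}b/s$. For large $m$, (\ref{gap}) gives $c_1(\GG)=0$. By stability, $\GG=\Sym^{b-n}\Omega_X$ over an open set $U$ whose complement has codimension at least two. As $b/(b-n)\le2$, the first assertion follows. We also see that $\mathscr J$ is trivial over $U$.

Let $\Gamma\subset X$ be a curve which meets $U$. Let $-\beta$ be the minimal slope of $\Omega_X$ on its normalization. The maximal slope is at most $(n-1)\beta$. Let $\Gamma'\subset Z$ be a curve of degree $e>0$ over $\Gamma$. The infimum of $\xi\cdot\Gamma'/e$ over such curves is $-\beta$. Hence on the normalization of $\Gamma'$ we have $\mu_{\max}(\Omega_Z)\le ne\beta$.

Because $\mathscr J$ is trivial at the general point of $\Gamma'$, some member of $|kL|$ has multiplicity $u<N/t$ along $\Gamma'$. Its leading term is a nonzero section of $\Sym^u\Omega_Z(kL)$ on the normalization. Therefore
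\[
 \omega\cdot\Gamma+s\,\xi\cdot\Gamma'/e\ \ge\ -un\beta/k\ \ge\ -s\beta/2.
\]
Taking the infimum, we get $\beta\le2\,\omega\cdot\Gamma/s$. This is the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_3}]
Put $Q=c_2(X)\cdot\omega^{n-2}$.

\emph{Step 1. The upper bound.}
Filter $H^0(X\times X,k\omega_1+k\omega_2)$ by the order of vanishing along the diagonal. By restriction to $\{x\}\times X$ and Lemma \ref{round} (1), a nonzero section has order at most $Ck$. Hence
\[
 h^0(k\omega)^2\le\sum_{0\le j\le Ck}h^0(Z,2k\omega+j\xi).
\]
Divide by $k^{2n}$ and let $k\to\infty$. By Lemma \ref{count} and Fatou's lemma,
\[
 \int_0^C\vol(2\omega+u\xi)\,du\ge c.
\]
The integrand is at most $Cu^{n-1}$. So $\vol(L_s)\ge c$ for some $s\in[c,C]$. By Lemma \ref{positive} there is $A=A(n)$ such that $\Omega_X\langle A\omega\rangle$ is nef on the general surface $X_2$ of the flag. The inequality $c_2\le c_1^2$ for nef bundles on a surface gives $Q\le2n^2A^2$.

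\emph{Step 2. Symmetric differentials when $Q$ is small.}
For $k\in a\ZZ$ and $p\ge2$ put
\[
 \chi_p(k):=(h^0-h^1)\bigl(X_p,\Sym^j\Omega_X(k\omega)|_{X_p}\bigr).
\]
It vanishes for $k\ll0$. For $p\ge3$ the restriction sequence gives
\begin{equation}\label{difference}
 \chi_p(k)-\chi_p(k-a)\ge\chi_{p-1}(k).
\end{equation}
Since $T_X=\bigwedge^{n-1}\Omega_X$, the twist $T_X\langle nA\omega\rangle$ is nef on $X_2$. Serre duality and Kodaira vanishing on its projective bundle give $\chi_2(k)=0$ for $k<-nA(j+n)$.

For the other $k$ we write $\chi_2=\chi-h^2$. We have $\mathrm{ch}_2(\Sym^j\Omega_X)=-r_j\frac{j(j+n)}{n(n+1)}c_2(X)$. The term $h^2$ is bounded by Serre duality and Lemma \ref{count}, as $K_{X_2}=(n-2)a\omega$. So Riemann--Roch gives
\[
 \chi_2(k)\ge r_j\,a^{n-2}\Bigl(\tfrac12\,\omega^n\max(k,0)^2-Qj^2-O(|k|+1)\Bigr).
\]
The implied constant may depend on $X$, $\omega$ and $a$, but not on $j$ or $k$. Summing (\ref{difference}) $n-2$ times, we get for $k>0$
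\begin{equation}\label{many}
 h^0(Z,k\omega+j\xi)\ge r_j\Bigl(k^n/n!-CQ(j+k)^n-O\bigl((j+k)^{n-1}\bigr)\Bigr).
\end{equation}

Let $s$ be a large integer, to be fixed in terms of $n$ at the end. Suppose that $Q$ is so small that $CQ(4ns+1)^n<1/(2\,n!)$, with $C$ as in (\ref{many}). We shall reach a contradiction, and this will prove the lower bound.

By (\ref{many}), $h^0(k\omega+j\xi)\ge r_jk^n/(2\,n!)$ for $j\le4nsk$ and large $k$. We draw two conclusions. First, Lemma \ref{positive} applies to $L_{4ns}$. Taking the $(n-1)$-st exterior power, we see that
\begin{equation}\label{tangent}
 T_X\langle\omega/2s\rangle\text{ is weakly positive.}
\end{equation}
Second, by (\ref{kunneth}),
\begin{equation}\label{big}
 r:=h^0(W,kM_s)\ge c\,s^{2n-1}k^{4n-1}.
\end{equation}

\emph{Step 3. Vanishing along the diagonal.}
Let $\Sigma\subset W$ be the set of points $(x,x,[v:v])$. It is isomorphic to $Z$, and $M_s|_\Sigma=2\omega+s\xi$. Its conormal bundle is an extension of $\pi^*\Omega_X(-\xi)$ by $\pi^*\Omega_X$. We filter the symmetric powers of this bundle, push forward to $X$, and apply Lemma \ref{count}. For fixed $\tau>0$ and large $k$, we find that vanishing to order $\tau k$ along $\Sigma$ imposes at most
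\[
 C(\tau k)^{2n}(sk)^{n-1}k^n
\]
conditions on $H^0(kM_s)$. By (\ref{big}) there is $c_0=c_0(n)>0$ such that the sections vanishing to order at least $c_0k\sqrt s$ along $\Sigma$ form a subspace of dimension at least $r/2$. We fix such a large $k$.

\emph{Step 4. The Wronskian.}
Take a basis $\sigma_1,\dots,\sigma_r$ of $H^0(kM_s)$, and consider $\det(\sigma_i(w_j))$ on $W^r$. For a point $w$, choose the basis so that its leading terms at $w$ are linearly independent. Then the order of the determinant at $(w,\dots,w)$ is $\sum_i\mult_w\sigma_i$. By Lemma \ref{round} (3), its order $p_0$ along the small diagonal satisfies
\[
 p_0\le Crk\,s^{(2n-1)/(4n-1)}\le rks.
\]
Its leading term along the small diagonal is a nonzero section $\Theta$ of
\[
 \Sym^{p_0}\bigl(\Omega_W^{\oplus(r-1)}\bigr)\otimes\OO(rkM_s).
\]
By Step 3, at every point of $\Sigma$ the multiplicity of $\Theta$ is at least
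\[
 u:=rk\Bigl(\tfrac12c_0\sqrt s-Cs^{(2n-1)/(4n-1)}\Bigr).
\]

The open set $\{v_1\neq0,\ v_2\ne0\}$ of $W$ is a principal $\CC^*$-bundle over $Z\times Z$, and $\Sigma$ maps onto the diagonal. The determinant is an eigenvector of $\CC^*$. So $\Theta$ descends to a section on $Z\times Z$ of
\[
 \Sym^{p_0}\bigl(\mathscr A^{\oplus(r-1)}\bigr)\otimes\bigl(\OO(rk\omega+j_1\xi)\boxtimes\OO(rk\omega+j_2\xi)\bigr).
\]
Here $\mathscr A$ is an extension of $\OO$ by $\Omega_{Z\times Z}$, and $j_1,j_2\ge0$ have sum $rks$. This section has multiplicity at least $u$ along the diagonal.

Restrict it to $\{z\}\times Z$ for very general $z$. There $\mathscr A$ has a filtration whose quotients are trivial bundles, $\pi^*\Omega_X$, and $\Omega_{Z/X}\subset\pi^*\Omega_X(-\xi)$. Taking a leading term, we obtain a nonzero section $\Theta'$ of
\[
 \pi^*\Omega_X^{\otimes p}\otimes\OO(rk\omega+j\xi),\qquad p\le rks,\quad j\le rks,
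\]
with multiplicity at least $u$ at $z$.

By (\ref{tangent}), the bundle $\Sym^l(T_X^{\otimes p})(lrk\omega)$ is generically generated for some $l>0$. We contract $(\Theta')^l$ with a suitable section of it. The result is a nonzero section of $2lrk\omega+lj\xi$ with multiplicity at least $lu$ at $z$. Lemma \ref{round} (2) now gives
\[
 \tfrac12c_0\sqrt s\le Cs^{(2n-1)/(4n-1)}+Cs^{(n-1)/(2n-1)}.
\]
Both exponents on the right are less than $1/2$, and the constants do not depend on $s$. This is a contradiction once $s$ is large in terms of $n$.
\end{proof}

\section{Proof of Theorem \ref{main_1}}

The automorphisms come from the following lemma. It is a consequence of standard Hodge theory; for threefolds see \cite{Sz}.

\begin{lemma}\label{finite}
Let $X$ be a strict Calabi--Yau manifold or a projective irreducible symplectic manifold. The ample classes $D\in\NS(X)$ with a given value of $D^n$ form finitely many orbits under $\Aut(X)$.
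\end{lemma}

\begin{proof}
By Matsusaka's theorem \cite{KoM}, a fixed multiple of each $D$ is very ample, and the resulting polarized manifolds are fibres of finitely many smooth polarized families over smooth quasi-projective bases. Consider one such base $T$.

Put $w=n$ in the strict case and $w=2$ in the symplectic case. Let $H_0\subset H^w(X,\ZZ)/\text{torsion}$ be the smallest saturated Hodge substructure containing $H^{w,0}$. It is primitive for every $D$. The form $\int xy\,D^{n-w}$ on $H_0$ depends only on $D^n$; for $w=2$ this follows from the Fujiki relation.

An isomorphism $X\cong X_t$ thus gives an integral Hodge class in $\mathrm{Hom}(H_0,H^w_{\mathrm{prim}}(X_t))$ whose norm does not depend on $t$. By \cite{CDK}, the Hodge classes of bounded norm form an algebraic variety which is finite over $T$. On a connected component containing one of our classes, the homomorphism is flat and injective. So $H^{w,0}(X_t)$ is flat there, and the Kodaira--Spencer map vanishes by the infinitesimal Torelli theorem. Stratify these components into finitely many connected smooth pieces. On each piece the isomorphism class of the polarized fibre is constant. Since $\NS(X)$ is torsion free, the lemma follows.
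\end{proof}

We also need a count of rational points near a hypersurface. It is due to Huxley and to Vaughan and Velani \cite{VV} for $l=2$, and to Huang \cite{Hu} for $l\ge3$.

\begin{theorem}[\cite{VV}, \cite{Hu}]\label{near}
Let $M\subset\RR^l$, $l\ge2$, be a compact piece of a real analytic hypersurface with nondegenerate second fundamental form, and let $\varepsilon>0$. For $R\ge2$ and $0<\delta<1/2$, the number of pairs $(a,h)\in\ZZ^l\times\ZZ$ with $1\le h\le R$ and $\dist(a/h,M)\le\delta/h$ is $O_{M,\varepsilon}(\delta R^l+R^{l-1+\varepsilon})$.
\end{theorem}

Fix an ample class $H\in\NS(X)$. Let $\KK\subset\KK'$ be the sections of the nef cone and of the pseudoeffective cone by the affine hyperplane $x\cdot H^{n-1}=1$. They are compact convex bodies. We identify this hyperplane with $\RR^{\rho-1}$ by means of integral linear forms.

\begin{prop}\label{curved}
Let $X$ be as in Lemma \ref{finite}, with $\rho\ge3$. Assume that $P$ has a nondegenerate irreducible factor $f$ which vanishes on a subset $\Xi\subset\partial\KK$ of positive measure. Then $X$ is as in Theorem \ref{main_1} {\rm (2)}.
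\end{prop}

\begin{proof}
Since $f$ vanishes on a real hypersurface, we may take it to be real. Write $P=f^eg$ with $f\nmid g$. As $\deg f\ge2$, we have $0<e\le n/2$. Shrinking $\Xi$, we may assume that it lies in a piece $M$ of $\{f=0\}$ to which Theorem \ref{near} applies, and on which $g$ and $df$ do not vanish.

The points of $\Xi$ are nef and not big, so they lie on $\partial\KK'$ as well. Almost every $\alpha\in\Xi$ is irrational and is a density point of $\Xi$ in $M$. By Alexandrov's theorem, we may also assume that $\partial\KK$ and $\partial\KK'$ are twice differentiable at $\alpha$. We keep only such points. At each of them $M$, $\partial\KK$ and $\partial\KK'$ agree to second order. Their common second fundamental form is semidefinite and nondegenerate, hence definite. So one choice of sign in $\ell=\pm df_\alpha$ satisfies
\begin{equation}\label{convex}
 \ell(x)\ge c\,|x-\alpha|^2\qquad(x\in\KK').
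\end{equation}
In this proof the constants $c$ and $C$ may depend on $X$ and $\alpha$.

\begin{claim}
We have $e=n/2$.
\end{claim}

\begin{proof}
For an irreducible symplectic manifold this is the Fujiki relation. Let $X$ be strict, and suppose that $e<n/2$.

Put $\omega_t=\alpha+tH$ for small $t>0$. Then $\omega_t^n$ has order $e$ in $t$, and $c_2(X)\cdot\omega_t^{n-2}$ is a nonzero polynomial in $t$. The number $e(n-2)/n$ is not an integer. So the conclusion of Theorem \ref{main_3} fails for all small $t$. Consequently there are nonzero pseudoeffective classes $E_t\in\NS(X)$ with
\begin{equation}\label{short}
 E_t\cdot\omega_t^{n-1}/\omega_t^n\le Ct^{-e/n}.
\end{equation}

The linear form $x\mapsto x\cdot\omega_t^{n-1}/\omega_t^n$ is the value of $dP/(nP)$ at $\omega_t$. It has an expansion
\[
 \frac{e}{n\ell(H)}\,\frac{\ell}{t}+\ell_0+O(t).
\]
Its value on $\omega_t$ is $1$, so $\ell_0(\alpha)=1-e/n>0$. By (\ref{convex}), $\ell$ vanishes on $\KK'$ only at $\alpha$. It follows that the form is at least $c(1+\ell/t)$ on $\KK'$ for small $t$.

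Write $E_t=hx$, where $x\in\KK'$ and $h=E_t\cdot H^{n-1}$ is a positive integer. Then (\ref{short}) gives
\[
 h\le Ct^{-e/n},\qquad h\,\ell(x)\le Ct^{1-e/n}.
\]
In particular $x\to\alpha$ as $t\to0$, and $h\to\infty$ because $\alpha$ is irrational. Eliminating $t$, we get $\ell(x)\le Ch^{-n/e}$. Fix $\kappa$ with $1<\kappa<n/(2e)$. By (\ref{convex}), for small $t$ we have
\[
 |x-\alpha|<h^{-\kappa},\qquad\dist(x,M)<h^{-2}.
\]

By Theorem \ref{near}, there are $O(R^{\rho-2+\varepsilon})$ points $x$ with denominator $h\in[R,2R]$ and $\dist(x,M)<h^{-2}$. The balls of radius $h^{-\kappa}$ about them cover a subset of $M$ of measure $O(R^{\varepsilon-(\kappa-1)(\rho-2)})$. For small $\varepsilon$ this is summable over $R=2^i$. By the Borel--Cantelli lemma, $\Xi$ has measure zero. This is a contradiction.
\end{proof}

Thus $P$ is proportional to $q^{n/2}$ for a quadratic form $q$. We can take $q$ rational and positive on ample classes. Its signature is $(1,\rho-1)$ by the Hodge index theorem.

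Let $\mathbb H$ be the hyperbolic space of positive rays in the component containing $H$. Let $O^+$ be the subgroup of $O(\NS(X),q)$ which preserves this component. It is a lattice in the isometry group of $\mathbb H$. Hence every boundary point, apart from countably many cusps, is a conical limit point \cite{Bo}. Choose a conical point $\alpha\in\Xi$. There are $g_i\in O^+$ such that the points $g_iH$ tend to $\alpha$ and stay within a bounded distance of the geodesic $\alpha+tH$.

Choose projective coordinates in which $\mathbb H=\{y>|x|^2\}$, the point $\alpha$ is the origin, and this geodesic is the positive $y$-axis. The boundary of $\KK$ agrees with that of $\mathbb H$ to second order at $\alpha$. So, for each $\varepsilon>0$, $\KK$ contains $\{y\ge(1+\varepsilon)|x|^2\}$ near the origin. The maps $(x,y)\mapsto(\tau x,\tau^2y)$ are isometries of $\mathbb H$. Therefore $\KK$ contains a ball of radius $R_i\to\infty$ about $g_iH$.

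In particular $g_iH$ is ample for large $i$, and $(g_iH)^n=H^n$. By Lemma \ref{finite}, infinitely many of these classes lie in one orbit of $\Aut(X)$. This group acts by isometries of $\mathbb H$ and preserves the nef cone. So $\KK$ contains arbitrarily large balls about a single point, and therefore $\KK=\overline{\mathbb H}$.

Now all classes in $O^+H$ are ample. They form finitely many orbits under $\Aut(X)$, again by Lemma \ref{finite}. As the stabilizer of $H$ in $O^+$ is finite, the image of $\Aut(X)$ has finite index.
\end{proof}

Near a big class, $\Nef(X)$ is polyhedral, and its facets are dual to extremal rays spanned by rational curves. This is the cone theorem for the klt pairs $(X,\varepsilon\Delta)$ with $\Delta$ effective and big; see \cite[Theorem 5.7]{Ka} and \cite[Theorem 3.7]{KMo}.

\begin{proof}[Proof of Theorem \ref{main_1}]
The two cases exclude each other. Assume that (1) fails. If $X$ were a nontrivial product, its nef cone would be the direct sum of the nef cones of the factors. Since $\rho\ge3$, its extremal rays would then have measure zero. So $X$ is strict or irreducible symplectic.

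Only countably many extreme points of $\KK$ are big. Hence the extreme points have positive measure in $\{f=0\}$ for some irreducible factor $f$ of $P$. Suppose that $f$ is degenerate. Then, outside a set of measure zero, the real hypersurface $\{f=0\}$ is foliated by the fibres of its Gauss map. These are open subsets of affine subspaces of positive dimension. Each such subspace meets $\KK$ in a convex set, whose extreme points have measure zero in the subspace. This contradicts Fubini's theorem. So $f$ is nondegenerate, and Proposition \ref{curved} gives (2).

In case (2), the image of $\Aut(X)$ is an arithmetic group acting on a Lorentzian cone. Such a group has a rational polyhedral fundamental domain on the convex hull of the rational points of the closed cone \cite{Lo}. This is the statement of Morrison's conjecture.
\end{proof}

\section{Proof of Theorem \ref{main_2}}

\begin{proof}
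If $X$ is a nontrivial product, then $P$ has a factor which does not involve all the variables, and such a factor is degenerate. So $X$ is strict or irreducible symplectic. By Proposition \ref{curved}, the zero set of $P$ has measure zero in $\partial\Nef(X)$. Hence almost every boundary point is big.

Let $\mathscr D$ be the cone defined by $x\cdot C\ge0$ for all $C\in\NN(X)$. It contains $\Nef(X)$. If it were larger, its interior would contain a nonempty open subset of $\partial\Nef(X)$, and hence a big boundary point. But such a point lies on $C^\perp$ for some $C\in\NN(X)$, so it is not an interior point of $\mathscr D$. Therefore $\mathscr D=\Nef(X)$. The formula for $\overline{\mathrm{NE}}(X)$ follows by duality.
\end{proof}

\end{document}
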